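\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,titlesec}

\newcommand{\nth}{\ifcase\value{section}Noughth\or First\or Second\or Third\or Fourth\fi}
\titleformat{\section}[display]{\centering\scshape}{\small Section the \nth.}{0pt}{}
\renewcommand{\thesubsection}{\S\arabic{subsection}}
\titleformat{\subsection}[runin]{\bfseries}{\thesubsection.}{1ex}{}[.]
\renewcommand{\abstractname}{\mdseries\scshape Argument}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{cited}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newenvironment{announce}[1]{\par\medskip\noindent\textbf{Theorem #1.}\ \itshape}{\par\medskip}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\g}{\mathfrak g}
\newcommand{\I}{\mathfrak I}
\DeclareMathOperator{\ad}{ad}
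\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{\Large\bfseries THE SEPARATION OF NILPOTENT GROUPS\\ BY POLYNOMIAL MAPS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{flushright}\small
\emph{Daedalus ipse dolos tecti ambagesque resolvit,\\ caeca regens filo vestigia.}\\
Virgil, \emph{Aeneid} VI
\end{flushright}

\begin{abstract}\noindent
We prove that the elements of any nilpotent group of class $c$ are separated by polynomial maps of degree at most $64c^9$ with values in abelian groups. Equivalently, the dimension subgroup $D_{64c^9+1}(G)$ of an arbitrary group $G$ is contained in $\gamma_{c+1}(G)$. This proves Plotkin's conjecture, with a polynomial bound, and shows that the dimension series and the lower central series always have the same intersection.

It follows that every polynomial functor with values in groups embeds in the adjoint group of a polynomial functor with values in nilpotent rings.

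\medskip\noindent\textsc{Mathematics Subject Classification.} Primary: 20C07. Secondary: 18A25, 20F18.
\end{abstract}

\noindent The theory of polynomial functors is built on the \emph{deviations} of Eilenberg and Mac Lane \cite{EM}. For functors between module categories, deviations tell the whole story. Xantcha \cite{X} organises them into the Labyrinth Category and recovers from it every such functor, polynomial or not. Polynomial functors also arise with values in non-abelian groups, as in the work of Baues and Pirashvili \cite{BP}, and their values are then nilpotent. To bring these within reach of the linear theory, one must answer a more basic question: \emph{do deviations of bounded order see all of a nilpotent group?}

Polynomial maps on arbitrary groups were studied by Passi \cite{Passi}. The elements of $G$ that no polynomial map of degree $n$ distinguishes from $1$ form the \emph{dimension subgroup}
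\[ D_{n+1}(G)=G\cap(1+I^{n+1}), \]
where $I$ is the augmentation ideal of $\Z G$. It contains the term $\gamma_{n+1}(G)$ of the lower central series, and the two were long expected to be equal. Rips \cite{Rips} found a group of class $3$ with $D_4\neq1$. Bartholdi and Mikhailov \cite{BM} have since shown that every abelian group of bounded exponent embeds in some quotient $D_n/\gamma_n$.

Shortly after Rips's example, Plotkin \cite{Plotkin} asked what survives of the expected equality. Does the dimension series of a nilpotent group at least terminate? He conjectured that it does. A companion problem asks whether $\bigcap D_n(G)=\bigcap\gamma_n(G)$ for every group. Both are discussed by Hartley \cite{Hartley} and by Mikhailov and Passi \cite{MP}.

Three positive results come closest. Sjogren \cite{Sjogren} bounds the \emph{exponent} of $D_n/\gamma_n$ in terms of $n$, which settles the torsion-free case. For a $p$-group of class $c<p$, one has $D_{c+1}=1$ \cite{Moran}. For a general finite $p$-group, Jennings's theorem \cite{Jennings} bounds the length of the series, but the bound grows with the exponent of the group. We know of no earlier bound, valid in every class, that depends on the class alone. Our main theorems supply one.

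\begin{announce}{\ref{T:Separation} (The Separation Theorem)}
If $G$ is nilpotent of class at most $c$, then $D_{64c^9+1}(G)=1$.
\end{announce}

\begin{announce}{\ref{T:Plotkin}}
For every group $G$ and every $c\ge1$,
\[ \gamma_{64c^9+1}(G)\subseteq D_{64c^9+1}(G)\subseteq\gamma_{c+1}(G). \]
In particular, $\bigcap_n D_n(G)=\bigcap_n\gamma_n(G)$.
\end{announce}

No finiteness hypothesis is made on $G$. The number $64c^9$ is what the proof gives, and we do not claim that it is close to optimal. For polynomial functors we obtain the following.

\begin{announce}{\ref{T:Linearisation} (The Linearisation Theorem)}
A polynomial functor of degree $n$, from an additive category to groups, embeds in $1+A$, where $A$ is a polynomial functor of degree at most $64n^{10}$ with values in nilpotent rings.
\end{announce}

The proof reduces to a finite $p$-group $G$ and a central element $z$ of order $p$. For a suitable power $q$ of $p$, depending only on $p$ and $c$, the $q$-th powers lie in a subgroup on which the logarithm is well behaved. Modulo this subgroup, Jennings's theory provides polynomial co-ordinates, or \emph{digits}. Thus $z$ is easily detected unless it lies in that subgroup. The difficulty is to move all of $G$ into the subgroup, by a map of bounded degree, without losing $z$. We do so by dividing each element by an approximation to its expansion in digits. The approximation is a polynomial, and it is a $p$-adic contraction strong enough to be blind to $z$. Example \ref{E:Cyclic} shows the idea in its simplest form.

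Several tools are borrowed. Lemma \ref{L:Jennings} is Jennings's basis theorem, in the generality that we need. The Second Section rests on Lazard's estimates for the Hausdorff series and on arguments familiar from the theory of uniform groups \cite{DDMS}. The polynomials of Lemma \ref{L:Amplify} are a form of the modulus-amplifying polynomials of complexity theory \cite{Toda,BT}. The new construction is that of the Third Section.

\tableofcontents

\setcounter{section}{-1}
\section{Polynomial Maps}

Throughout, $p$ is a prime and $\Z_p$ is the ring of $p$-adic integers. A map from a group $G$ to an abelian group is always extended linearly to $\Z G$. The augmentation ideals of $\Z G$ and $\F_pG$ are denoted by $I$ and $\I$.

\subsection{Deviations}

\begin{definition}
Let $\phi$ be a map from a group $G$ to an abelian group. Its $n$-th \textbf{deviation} is
\[ \phi(x_1\diamond\dots\diamond x_{n+1})=\phi\big((x_1-1)\cdots(x_{n+1}-1)\big). \]
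The map is \textbf{polynomial} of degree at most $n$ if this vanishes identically, that is, if $\phi(I^{n+1})=0$.
\end{definition}

For abelian $G$, this is the definition used in \cite{EM} and \cite{X}. Since $I^{n+1}$ is an ideal, the translates $x\mapsto\phi(axb)$ have the same degree as $\phi$.

\begin{lemma}\label{L:Rules}\leavevmode
\begin{enumerate}
\item[(a)] If two maps to a commutative ring have degrees at most $m$ and $n$, their product has degree at most $m+n$.
\item[(b)] If $\pi\colon\Phi\to G$ is a surjective homomorphism, then $\phi$ and $\phi\pi$ have the same degree.
\item[(c)] If $\Phi$ is a free group of finite rank, every map $\Phi\to\F_p$ of degree at most $n$ lifts to a map $\Phi\to\Z_p$ of degree at most $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The diagonal $\Delta$ of the group ring satisfies
\[ \Delta(x-1)=(x-1)\otimes x+1\otimes(x-1). \]
Hence $\Delta I^k\subseteq\sum_i I^i\otimes I^{k-i}$, which gives (a). For (b), note that $\pi$ maps $I(\Phi)^k$ onto $I(G)^k$. For (c), the Magnus expansion shows that $\Z\Phi/I^{n+1}$ is a free abelian group.
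\end{proof}

By (a), a polynomial of total degree $d$ in maps of degree at most $n$ has degree at most $dn$, \emph{however many variables it has}. This is why our bounds will not depend on the number of generators of the group.

\subsection{Dimension Subgroups}

\begin{definition}
The $n$-th \textbf{dimension subgroup} of $G$ is the normal subgroup $D_n(G)=G\cap(1+I^n)$.
\end{definition}

If $\phi$ has degree at most $n$ and $\phi(g)\neq\phi(1)$, then $g\notin D_{n+1}(G)$. Homomorphisms map $D_n$ into $D_n$. We shall use two known results.

\begin{cited}[Jennings \cite{Jennings}, Lazard \cite{Lazard}]
If $\Gamma$ is a finite $p$-group, then
\[ \Gamma\cap(1+\I^k)=\prod_{ip^j\ge k}\gamma_i(\Gamma)^{p^j}. \]
\end{cited}

In particular, suppose that $\Gamma$ has class at most $c$ and exponent dividing $q$, where $q\geq p$ is a power of $p$. The right-hand side is then trivial for $k>cq/p$. So the maps $\Gamma\to\F_p$ of degree at most $cq/p$ separate the points of $\Gamma$.

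\begin{cited}[Moran \cite{Moran}; also a consequence of \cite{Sjogren}]
If $G$ is a finite $p$-group of class at most $c$, and $p>c$, then $D_{c+1}(G)=1$.
\end{cited}

\section{Digits}

In this section, $\Gamma$ is a finite $p$-group and $A=\F_p\Gamma$.

\subsection{Jennings Bases}

\begin{definition}
A \textbf{Hopf filtration} is a chain of subspaces
\[ A=A_0\supseteq A_1=\I\supseteq A_2\supseteq\cdots, \]
eventually zero, such that $A_iA_j\subseteq A_{i+j}$ and $\Delta A_m\subseteq\sum_i A_i\otimes A_{m-i}$.
\end{definition}

The powers of $\I$ are an example. Given a Hopf filtration, put $\Gamma_k=\Gamma\cap(1+A_k)$ for $k\geq1$. The identity
\[ gh-1=(g-1)+(h-1)+(g-1)(h-1) \]
shows that $\Gamma_k$ is a subgroup, and that $g\mapsto g-1$ embeds $\Gamma_k/\Gamma_{k+1}$ in the vector space $A_k/A_{k+1}$.

\begin{definition}
A \textbf{Jennings basis} is a sequence $b_1,\dots,b_n$ in $\Gamma$, with weights $k_1,\dots,k_n$, whose members of weight $k$ lie in $\Gamma_k$ and represent a basis of $\Gamma_k/\Gamma_{k+1}$, for each $k$. No condition is placed on the order of the sequence.
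\end{definition}

\begin{lemma}\label{L:Jennings}
Let $b_1,\dots,b_n$ be a Jennings basis.
\begin{enumerate}
\item[(a)] The monomials $(b_1-1)^{m_1}\cdots(b_n-1)^{m_n}$, with $0\le m_i<p$ and $\sum m_ik_i\ge m$, form a basis of $A_m$.
\item[(b)] Every $g\in\Gamma$ can be written uniquely as
\[ g=b_1^{a_1(g)}\cdots b_n^{a_n(g)},\qquad 0\le a_i(g)<p. \]
The \textbf{digit} $a_i$, read modulo $p$, vanishes on $A_{k_i+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the graded bialgebra $\gr A$, the classes $\beta_i$ of the $b_i-1$ are primitive and linearly independent. Suppose there were a non-trivial relation among the monomials $\beta_1^{m_1}\cdots\beta_n^{m_n}$, and let $\ell$ be the greatest length $\sum m_i$ occurring in it. Apply the iterated coproduct with $\ell$ factors, and project to $(\gr_{>0}A)^{\otimes\ell}$. Shorter monomials are killed. A monomial of length $\ell$ goes to the sum of all permutations of the tensor $\beta_1^{\otimes m_1}\otimes\dots\otimes\beta_n^{\otimes m_n}$. These sums are independent, because $\prod m_i!\neq0$ in $\F_p$, and we have a contradiction. There are $p^n=|\Gamma|$ monomials, so they form a basis of $\gr A$. This proves (a).

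When $b_1^{a_1}\cdots b_n^{a_n}$ is expanded in this basis, the co-efficient of $b_i-1$ is $a_i$. Hence the $p^n$ products are distinct, and (b) follows.
\end{proof}

\subsection{Separating Families}

An algebra of functions that separates the points of a finite set contains every function. We need a version of this fact that controls degrees.

\begin{theorem}\label{T:Stone}
Let $V$ be a vector space of maps $\Gamma\to\F_p$ of degree at most $s$. Assume that $V$ contains the constants, is stable under left and right translations, and separates points. Then every map $\Gamma\to\F_p$ of degree at most $s$ is a linear combination of products of at most $s^2$ members of $V$.
\end{theorem}

\begin{proof}
Let $O_m$ be the span of the products $v_1\cdots v_r$ of non-zero members of $V$ with $\sum\deg v_i\le m$. Let $A_m\subseteq A$ be the annihilator of $O_{m-1}$, with $A_0=A$. We claim that this is a Hopf filtration.

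The space $O_0$ consists of the constants, and $O_m$ contains all maps when $m$ is large. The inclusions $O_iO_j\subseteq O_{i+j}$ give the condition on $\Delta$.

For the multiplicative condition, choose a basis $(v_\alpha)$ of $V$ adapted to the filtration by degree, and put $d_\alpha=\deg v_\alpha$. The members of $V$ of degree less than $d$ are exactly those that kill $\I^d$. Hence there are elements $u_\alpha\in\I^{d_\alpha}$ dual to the $v_\alpha$. Since $V$ is stable under translations on both sides, each $v\in V$ satisfies
\[ v(xy)=\sum_{\alpha,\beta}v(u_\alpha u_\beta)\,v_\alpha(x)\,v_\beta(y), \]
and $v(u_\alpha u_\beta)=0$ when $d_\alpha+d_\beta>\deg v$. Multiplying such formulae, we see that, for $f\in O_m$, the map $(x,y)\mapsto f(xy)$ lies in $\sum_iO_i\otimes O_{m-i}$. Therefore $A_iA_j\subseteq A_{i+j}$, and the claim is proved.

As $V\subseteq O_s$ separates points, $\Gamma_{s+1}=1$. So all weights in a Jennings basis are at most $s$, and a monomial of weight greater than $s^2$ has more than $s$ factors. Lemma \ref{L:Jennings}(a) gives $A_{s^2+1}\subseteq\I^{s+1}$. Dually, every map of degree at most $s$ belongs to $O_{s^2}$. Each product spanning $O_{s^2}$ has at most $s^2$ non-constant factors.
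\end{proof}

\subsection{Amplification}

\begin{lemma}\label{L:Amplify}
For each $k\ge1$ there is a polynomial $w\in\Z_p[t]$, of degree less than $pk$, with the following properties, for all $t,t'\in\Z_p$.
\begin{enumerate}
\item[(a)] If $t\equiv a \pmod p$ with $0\le a<p$, then $w(t)\equiv a\pmod{p^k}$.
\item[(b)] If $t\equiv t'\pmod{p^e}$ with $e\ge1$, then $w(t)\equiv w(t')\pmod{p^{e+k-1}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The monic polynomials $(t-a)^k$, for $0\le a<p$, are pairwise comaximal in $\Z_p[t]$. So there is a $w$ of degree less than $pk$ such that $w(t)=a+(t-a)^kg_a(t)$ for every $a$, with $g_a\in\Z_p[t]$. This gives (a).

For (b), choose $a$ so that $u=t-a$ and $u'=t'-a$ lie in $p\Z_p$. Then
\[ w(t)-w(t')=(u^k-u'^k)\,g_a(t)+u'^k\big(g_a(t)-g_a(t')\big), \]
and both terms are divisible by $p^{e+k-1}$.
\end{proof}

\begin{example}\label{E:Cyclic}
For $p=k=2$, we have $w(t)=3t^2-2t^3$. Let $G=\Z/2^e$ with $e\ge2$, and let $z=2^{e-1}$. Then $w(x)$ has the parity of $x$, and $w(x+z)=w(x)$. So the cubic map $\psi(x)=x-w(x)$ sends $G$ into $2G$ and satisfies $\psi(x+z)=\psi(x)+z$. Its degree does not depend on $e$.
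\end{example}

\section{Logarithms}

In this section and the first two paragraphs of the next, we fix an integer $c$ and a prime $p\le c$. Let $p^\tau$ be the largest power of $p$ not exceeding $c$, and put
\[ q=\begin{cases}p^{\tau+1}&\text{if $p$ is odd,}\\ 2^{\tau+2}&\text{if $p=2$,}\end{cases}
\qquad\qquad s=\frac{cq}{p}\le 2c^2. \]

\subsection{The Hall Completion}

Let $\Phi$ be the free group on a finite set. Let $\g$ be the free nilpotent Lie algebra of class $c$ over $\Q_p$ on the same set. The Hausdorff series
\[ x*y=x+y+\tfrac12[x,y]+\cdots \]
makes $\g$ a group. In this group, the $a$-th power of $x$ is $ax$, and conjugation by $x$ is the linear map $e^{\ad x}$. Let $\lambda\colon\Phi\to(\g,*)$ be the homomorphism that fixes the generators, and let $F$ be the closure of its image.

We use the following standard facts.
\begin{itemize}
\item The group $F$ is the completion of $\Phi/\gamma_{c+1}(\Phi)$ over the binomial ring $\Z_p$, in the sense of Hall \cite{Hall}. It is compact and open in $\g$. Every homomorphism from $\Phi$ to a finite $p$-group of class at most $c$ factors through a continuous homomorphism on $F$.
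\item The component of degree $j+1$ of the Hausdorff series is $p^{-\lfloor j/(p-1)\rfloor}$ times a $\Z_p$-linear combination of Lie monomials (Lazard's estimate; see \cite{Bourbaki}, Chapter II, \S8).
\end{itemize}

\begin{lemma}\label{L:Log}
As a map to the additive group of $\g$, the map $\lambda$ has degree at most $c$.
\end{lemma}

\begin{proof}
Embed $\g$ in the free associative algebra, truncated above degree $c$. The map $x\mapsto\exp\lambda(x)$ is multiplicative, so it sends $I^{j+1}$ to series with no terms of degree at most $j$. Thus the co-efficient of a word of length $j$ in $\exp\lambda(x)$ is a map of degree at most $j$. A co-efficient of the logarithm is a linear combination of products of such maps, the words in each product having total length at most $c$. Now apply Lemma \ref{L:Rules}(a).
\end{proof}

\subsection{Distortion}

Let $L$ be the $\Z_p$-span of $F$ in $\g$, and put
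\[ H=qL. \]

\begin{definition}
A \textbf{stable lattice} is a $\Z_p$-submodule of $L$ that is stable under conjugation by $F$.
\end{definition}

The span of any normal subgroup of $F$ is a stable lattice. The next lemma compares additive and multiplicative cosets.

\begin{lemma}\label{L:Distortion}
Let $M$ be a stable lattice, and let $x\in L$ and $y\in M$. Consider the two elements
\[ (x*y)-x\qquad\text{and}\qquad(-x)*(x+y). \]
\begin{enumerate}
\item[(a)] Both lie in $q^{1-c}M$.
\item[(b)] If $x\in H$ and $M\subseteq H$, both lie in $y+pM$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $f\in F$, we have
\[ \ad f=\sum_{k=1}^{c-1}\frac{(-1)^{k-1}}{k}\big(e^{\ad f}-1\big)^k. \]
So $p^\tau\ad f$ preserves $M$. By linearity, $p^\tau[L,M]\subseteq M$.

Each of the two elements equals $y$ plus terms of degree $j+1$, for $1\le j\le c-1$. Every monomial that occurs contains $y$. Hence the term of degree $j+1$ is $p^{-\lfloor j/(p-1)\rfloor}$ times a $\Z_p$-linear combination of brackets
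\[ [x_1,[x_2,\dots[x_j,y]\dots]],\qquad x_i\in\{x,y\}. \]
It therefore lies in $p^{-\lfloor j/(p-1)\rfloor-j\tau}M\subseteq q^{-j}M$, which proves (a).

In case (b), all the $x_i$ lie in $qL$, and we gain a factor $q^j$. The resulting exponent of $p$ is $j-\lfloor j/(p-1)\rfloor$ if $p$ is odd, and $j$ if $p=2$. In either case it is at least $1$.
\end{proof}

\subsection{Deep Subgroups}

\begin{theorem}\label{T:Deep}\leavevmode
\begin{enumerate}
\item[(a)] A closed normal subgroup $K$ of $F$ that is contained in $H$ is a stable lattice, and $x*K=x+K$ for all $x\in H$.
\item[(b)] $H$ is an open normal subgroup of $F$, and $F/H$ has exponent dividing $q$.
\item[(c)] If $S$ is a closed normal subgroup of $F$ with span $M$, then $qM\subseteq S$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Let $M$ be the span of $K$, so that $M\subseteq H$. Lemma \ref{L:Distortion}(b), applied to $p^iM$, gives
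\[ x*y\equiv x+y\pmod{p^{i+1}M},\qquad x\in M,\quad y\in p^iM. \]
Hence the image of $K\cap p^iM$ in $p^iM/p^{i+1}M$ is an additive subgroup. It contains the image of $p^iK$, so it is everything.

Let $m\in M$, and suppose that $x\in K$ is congruent to $m$ modulo $p^iM$. Choose $y\in K\cap p^iM$ congruent to $m-x$ modulo $p^{i+1}M$. Then $x*y\in K$ is congruent to $m$ modulo $p^{i+1}M$. Since $K$ is closed, we conclude that $K=M$. The two statements of Lemma \ref{L:Distortion}(b) now give $x*K\subseteq x+K$ and $x+K\subseteq x*K$.

(b) By Lemma \ref{L:Distortion}(b), $H$ is a subgroup of $(\g,*)$. It is open and normalised by $F$. By (a), $F\cap H$ is a lattice. It contains the $q$-th power $qx$ of each $x\in F$, so it equals $H$.

(c) Likewise, $S\cap H$ is a lattice containing $qS$.
\end{proof}

\section{The Separation Theorem}

Put $B=F/H$. This is a finite $p$-group of class at most $c$ and exponent dividing $q$. By the Jennings--Lazard theorem, the points of $B$, and of each of its quotients, are separated by $\F_p$-valued maps of degree at most $s$.

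\subsection{Levels}

Fix an open normal subgroup $S$ of $F$, and let $\Sigma=\lambda^{-1}(S)$. Call a map $\alpha\colon\Phi\to\Z_p$ \textbf{invariant modulo $p^e$} if
\[ \alpha(xy)\equiv\alpha(x)\pmod{p^e},\qquad x\in\Phi,\quad y\in\Sigma. \]

\begin{definition}
Let $e\ge1$. Denote by $V_e$ the space of reductions modulo $p$ of those maps $\Phi\to\Z_p$ that have degree at most $s$ and are invariant modulo $p^e$. Put
\[ K_e=\{\,y\in\Phi : v(xy)=v(x)\text{ for all $v\in V_e$ and $x\in\Phi$}\,\}, \]
and let $B_e$ be the image of $K_e$ in $B$.
\end{definition}

The space $V_e$ is finite-dimensional and contains the constants. It is stable under translations on both sides, because $\Sigma$ is normal. The group $K_e$ is the kernel of the action of $\Phi$ on $V_e$ by right translation. This action is unipotent, so $\Phi/K_e$ is a finite $p$-group. The $B_e$ form an increasing chain of normal subgroups of $B$.

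\begin{lemma}\label{L:Ends}
The group $B_1$ is contained in the image $\bar S$ of $S$ in $B$. For large $e$, we have $B_e=B$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:Rules}(c), every map $B/\bar S\to\F_p$ of degree at most $s$ pulls back to a member of $V_1$. These maps separate the points of $B/\bar S$, whence the first assertion.

For the finite $p$-group $\Phi/\Sigma$, the group $I/I^{s+1}$ is killed by some $p^{e_0}$. If $\alpha$ has degree at most $s$ and is invariant modulo $p^e$, it follows that
\[ p^{e_0}\big(\alpha(x)-\alpha(1)\big)\equiv0\pmod{p^e}. \]
So $V_e$ consists of constants when $e>e_0$, and then $K_e=\Phi$.
\end{proof}

The next two lemmas are the heart of the proof. The first lifts functions on $B/B_e$ to precision $p^e$. The second shows that the elements of $B_e$ have lifts whose order modulo $S$ is not much more than $p^e$.

\begin{lemma}\label{L:Lift}
Every map $B/B_e\to\F_p$ of degree at most $s$, pulled back to $\Phi$, is the reduction of a map $\Phi\to\Z_p$ that has degree at most $s^3$ and is invariant modulo $p^e$.
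\end{lemma}

\begin{proof}
Regard $V_e$ as a space of maps on $\Gamma=\Phi/K_e$. It separates points. Indeed, if $v(x)=v(x')$ for all $v\in V_e$, then stability under left translation gives $v(u)=v(ux^{-1}x')$ for all $u$ and $v$, so that $x^{-1}x'\in K_e$.

The given map factors through $\Gamma$. By Theorem \ref{T:Stone}, it is a polynomial of total degree at most $s^2$ in members of $V_e$. Lift the co-efficients to $\Z$. Lift each member of $V_e$ to a map of degree at most $s$ that is invariant modulo $p^e$.
\end{proof}

\begin{lemma}\label{L:Order}
Every element of $B_e$ is the image of some $t\in F$ whose $(p^eq^{2c})$-th power lies in $S$.
\end{lemma}

\begin{proof}
Let $M$ be the span of $S$. Choose a basis $(v_j)$ of $L$ and integers $m_j\geq0$ such that $(p^{m_j}v_j)$ is a basis of $M$. Write $\lambda(x)=\sum_jX_j(x)v_j$. By Lemma \ref{L:Log}, each $X_j\colon\Phi\to\Z_p$ has degree at most $c$. Call the index $j$ \emph{high} if $p^{m_j}\ge p^eq^c$, and \emph{low} otherwise.

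Let $j$ be high, $x\in\Phi$ and $y\in\Sigma$. By Lemma \ref{L:Distortion}(a),
\[ u=X_j(xy)-X_j(x)\in p^{m_j}q^{1-c}\Z_p\subseteq p^eq\,\Z_p. \]
For $X\in\Z_p$ and $n<q$, Vandermonde's identity gives
\[ \binom{X+u}{n}-\binom Xn=\sum_{l=1}^n\frac ul\binom{u-1}{l-1}\binom X{n-l}\in p^e\Z_p. \]
Thus, whenever $p^i<q$, the map $\binom{X_j}{p^i}$ is invariant modulo $p^e$. It takes values in $\Z_p$ and has degree at most $cq/p=s$. So its reduction belongs to $V_e$.

Now let $x\in K_e$. Each of these reductions takes the same value at $x$ as at $1$, namely $0$. By Lucas's theorem, $\binom X{p^i}$ is congruent modulo $p$ to the $i$-th $p$-adic digit of $X$. Hence $X_j(x)\in q\Z_p$ for all high $j$. Separating the high from the low co-ordinates, we obtain
\[ \lambda(x)=h+y,\qquad h\in H,\quad y\in M'=L\cap p^{-e}q^{-c}M. \]
Put $t=(-h)*\lambda(x)$. This element lies in $F$ and has the same image in $B$ as $x$. Since $M'$ is a stable lattice, Lemma \ref{L:Distortion}(a) gives $t\in q^{1-c}M'$. Therefore $p^eq^{2c}\,t\in qM$, and $qM\subseteq S$ by Theorem \ref{T:Deep}(c).
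\end{proof}

\subsection{Descent to the Deep Subgroup}

We can now carry out the construction of Example \ref{E:Cyclic} in general.

\begin{theorem}\label{T:Descent}
Let $R\subset S$ be open normal subgroups of $F$, with $|S/R|=p$ and $S\subseteq R*H$. There is a map $\psi\colon\Phi\to\g$, of degree at most $64c^9$, with values in $H$, such that
\[ \psi(xy)\in\psi(x)*\lambda(y)*R,\qquad x\in\Phi,\quad y\in\Sigma=\lambda^{-1}(S). \]
\end{theorem}

\begin{proof}
\emph{Step 1: a basis adapted to the levels.} Filter $\F_pB$ by the powers of $\I$, and put $J_k=B\cap(1+\I^k)$, so that $J_{s+1}=1$. In each vector space $J_k/J_{k+1}$, the images of the groups $B_e\cap J_k$ form a flag. By Lemma \ref{L:Ends}, the flag ends with the whole space. Choose a basis adapted to it. If a basis vector first appears at stage $e$, represent it by an element of $B_e\cap J_k$, and call $e$ its \emph{level}.

This produces a Jennings basis $b_1,\dots,b_n$ of $B$, with levels $e_i$. Order it so that $e_1\ge\dots\ge e_n$. By Lemma \ref{L:Jennings}(b), its digits $a_i$, read modulo $p$, have degree at most $s$. We also regard the digits as maps on $\Phi$.

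The number of $b_i$ of level at most $e$ is $\log_p|B_e|$. So the products formed from these $b_i$ alone, with exponents less than $p$, exhaust $B_e$. Since these $b_i$ come last, multiplication on the right by an element of $B_e$ does not change the other digits. In other words, if $e_i\ge2$, then $a_i$ factors through $B/B_{e_i-1}$.

\emph{Step 2: lifts.} We lift each $b_i$ to an element $t_i\in F$, and each $a_i\bmod p$ to a map $\alpha_i^0\colon\Phi\to\Z_p$ of degree at most $s^3$.
\begin{itemize}
\item If $e_i=1$, take $t_i\in R$. This is possible by Lemma \ref{L:Ends}, since $R$ and $S$ have the same image in $B$. Take $\alpha_i^0$ from Lemma \ref{L:Rules}(c).
\item If $e_i\ge2$, take $t_i$ from Lemma \ref{L:Order}. Its order modulo $R$ then divides $p^{e_i+1}q^{2c}$. Take $\alpha_i^0$ from Lemma \ref{L:Lift}, invariant modulo $p^{e_i-1}$.
\end{itemize}

\emph{Step 3: amplification.} Define $k$ by $p^k=p^3q^{2c}$. Let $w$ be the polynomial of Lemma \ref{L:Amplify}, and put $\alpha_i=w(\alpha_i^0)$. Then:
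\begin{enumerate}
\item[(i)] $\alpha_i(x)\equiv a_i(x)\pmod q$, for all $i$ and $x$;
\item[(ii)] if $e_i\ge2$, then $\alpha_i$ is invariant modulo $p^{e_i+k-2}=p^{e_i+1}q^{2c}$.
\end{enumerate}
Define $\sigma\colon\Phi\to F$ by
\[ \sigma(x)=t_1^{\alpha_1(x)}*\dots*t_n^{\alpha_n(x)}. \]
Since $B$ has exponent dividing $q$, property (i) shows that $\sigma(x)$ and $\lambda(x)$ have the same image in $B$. Modulo $R$, the factors of level $1$ are trivial. By (ii), each of the other factors is unchanged modulo $R$ when $x$ is multiplied by an element of $\Sigma$. Therefore
\[ \psi(x)=\sigma(x)^{-1}*\lambda(x) \]
lies in $H$ and satisfies the required relation.

\emph{Step 4: the degree.} We have $p\tau\le p^\tau\le c$ and $p\le c$, so $p\log_pq\le3c$. Since $c\geq2$,
\[ \deg w<pk=3p+2c\,p\log_pq\le3c+6c^2\le8c^2. \]
Thus $\deg\alpha_i\le8c^2s^3\le64c^8$. Finally,
\[ \psi(x)=\big({-\alpha_n(x)}\,t_n\big)*\dots*\big({-\alpha_1(x)}\,t_1\big)*\lambda(x). \]
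As $\g$ has class $c$, this is a Lie polynomial of degree at most $c$ in its $n+1$ factors, whatever the value of $n$. The co-ordinates of $\psi$ are therefore polynomials of total degree at most $c$ in the $\alpha_i$ and the co-ordinates of $\lambda$. By Lemmas \ref{L:Rules}(a) and \ref{L:Log}, $\psi$ has degree at most $64c^9$.
\end{proof}

\subsection{Plotkin's Conjecture}

\begin{theorem}[The Separation Theorem]\label{T:Separation}
If $G$ is nilpotent of class at most $c$, where $c\geq1$, then $D_{64c^9+1}(G)=1$.
\end{theorem}

\begin{proof}
Put $m=64c^9$, and suppose that $1\ne g\in D_{m+1}(G)$. The relation $g-1\in I^{m+1}$ involves only finitely many elements, so we may assume that $G$ is finitely generated. Such a group is residually finite, and a finite nilpotent group is a product of groups of prime power order. So we may assume that $G$ is a finite $p$-group. By Moran's theorem, $p\le c$. The non-trivial normal subgroup $D_{m+1}(G)$ contains a central element $z$ of order $p$.

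Choose a surjection $\Phi\to G$, and write it as $\pi\lambda$, with $\pi\colon F\to G$ continuous. Let $R=\ker\pi$ and $S=\pi^{-1}\langle z\rangle$. The group $G/\pi(H)$ is a quotient of $B$, so its points are separated by maps of degree at most $s\le m$. Hence $z\in\pi(H)$, that is, $S\subseteq R*H$.

Let $\psi$ be given by Theorem \ref{T:Descent}, and put $K=H\cap R$. By Theorem \ref{T:Deep}(a), $K$ is a lattice, and for $h,h'\in H$ we have
\[ \pi(h)=\pi(h')\iff h-h'\in K. \]
The relation satisfied by $\psi$ reads
\[ \pi\psi(xy)=\pi\psi(x)\cdot\pi\lambda(y),\qquad x\in\Phi,\quad y\in\Sigma. \]
Take first $y\in\ker\pi\lambda$. We find that $\psi$ induces a map $\bar\psi$ from $G$ to the additive group $\g/K$. By Lemma \ref{L:Rules}(b), $\bar\psi$ has degree at most $m$. Take next $x=1$ and $\pi\lambda(y)=z$. We find that $\bar\psi(z)\ne\bar\psi(1)$. This contradicts $z\in D_{m+1}(G)$.
\end{proof}

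\begin{theorem}\label{T:Plotkin}
For every group $G$ and every $c\ge1$,
\[ \gamma_{64c^9+1}(G)\subseteq D_{64c^9+1}(G)\subseteq\gamma_{c+1}(G). \]
In particular, $\bigcap_nD_n(G)=\bigcap_n\gamma_n(G)$.
\end{theorem}

\begin{proof}
The inclusion $\gamma_n\subseteq D_n$ is classical. For the other, apply Theorem \ref{T:Separation} to $G/\gamma_{c+1}(G)$.
\end{proof}

\section{Polynomial Functors}

\subsection{Nilpotent Rings}

For a group $G$, let $P_m(G)=I/I^{m+1}$. This is a ring without unit, whose $(m+1)$-th power is zero. When $A$ is a nilpotent ring, $1+A$ denotes its adjoint group. The Separation Theorem can be restated as an embedding theorem of Ado's type, with no restriction on torsion.

\begin{theorem}\label{T:Ado}
Let $m=64c^9$. On the category of nilpotent groups of class at most $c$, the natural homomorphism $G\to1+P_m(G)$ is injective. In particular, each such group acts faithfully on an abelian group, stabilising a series of length $m+1$.
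\end{theorem}

\begin{proof}
The kernel is $D_{m+1}(G)$. For the second assertion, take $\Z G/I^{m+1}$, filtered by the powers of $I$.
\end{proof}

\subsection{Functors with Values in Groups}

Let $E$ be a functor from an additive category to groups, with $E(0)=1$. For a direct sum $M_0\oplus\dots\oplus M_n$, let $\epsilon_j$ be the endomorphism of $E(M_0\oplus\dots\oplus M_n)$ induced by the projection that kills $M_j$. The $\epsilon_j$ are commuting idempotents.

\begin{definition}
The functor $E$ is \textbf{polynomial} of degree at most $n$ if $\bigcap_{j=0}^n\ker\epsilon_j=1$ for all objects $M_0,\dots,M_n$.
\end{definition}

For functors with abelian values, this is the usual vanishing of the cross-effect of rank $n+1$.

\begin{theorem}[The Linearisation Theorem]\label{T:Linearisation}
Let $E$ be polynomial of degree at most $n$, where $n\geq1$, and put $A=P_m\circ E$ with $m=64n^9$. Then $E$ embeds naturally in $1+A$. As a functor to abelian groups, $A$ is polynomial of degree at most $64n^{10}$.
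\end{theorem}

\begin{proof}
Let $x_0,\dots,x_n\in E(M)$, and let $\iota_j\colon M\to M^{n+1}$ be the inclusions. The iterated commutator of the elements $E(\iota_j)(x_j)$ is killed by every $\epsilon_j$, so it is trivial. Applying the map induced by the sum $M^{n+1}\to M$, we obtain $[x_0,\dots,x_n]=1$. Thus $E(M)$ has class at most $n$, and Theorem \ref{T:Ado} gives the embedding.

We claim that $E(M_0\oplus\dots\oplus M_n)$ is generated by the images of the $\epsilon_j$. Put $\delta_j(x)=x\,\epsilon_j(x)^{-1}$. The map $\delta_j$ takes values in $\ker\epsilon_j$ and preserves each $\ker\epsilon_i$. Hence $\delta_n\cdots\delta_0(x)=1$ for every $x$, and the claim follows.

Now consider a direct sum with $r=nm+1$ summands. Apply the claim repeatedly, grouping the summands into $n+1$ non-empty blocks. We find that the value of $E$ is generated by elements that each come from a partial sum with at most $n$ summands. The value of $A$ is spanned by products of at most $m$ factors $x^{\pm1}-1$, with $x$ such a generator. Each product comes from a partial sum with at most $nm$ summands, so it is fixed by one of the $r$ idempotents $\epsilon_j$. It is therefore killed by $\prod_j(1-\epsilon_j)$, the projection onto the cross-effect of rank $r$. So this cross-effect vanishes.
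\end{proof}

When the source is the category of finitely generated free abelian groups, the underlying functor of $A$ is one of those classified in \cite{X}. Thus every polynomial functor to groups is contained in the adjoint group of a nilpotent ring whose additive structure is a module over the Labyrinth Category.

\subsection{Polynomial Cocycles}

Passi's approach to dimension subgroups \cite{Passi} passes through polynomial cocycles with values in $\T=\Q/\Z$. The Separation Theorem shows that, on nilpotent groups, these account for all central extensions by $\T$.

\begin{theorem}
Let $G$ be nilpotent of class at most $c$, acting trivially on $\T$. Every class in $H^2(G;\T)$ is represented by a cocycle that has degree at most $m=64(c+1)^9$ in each variable.
\end{theorem}

\begin{proof}
Let $1\to\T\to E\to G\to1$ be the central extension, so that $E$ has class at most $c+1$. Let $I$ be its augmentation ideal, and let $\mathfrak t$ be the additive span of the elements $t-1$, for $t\in\T$. We claim that the homomorphism
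\[ \T\to I/(\mathfrak tI+I^{m+1}),\qquad t\mapsto t-1, \]
is injective.

Suppose first that $E$ is a torsion group, so that $I/I^{m+1}$ is a torsion group too. We show by descending induction on $k\geq1$ that $\mathfrak tI^k\subseteq I^{m+1}$. This is clear for $k=m$. If it holds for $k+1$ and $u\in I^k$, then $t\mapsto(t-1)u$ is a homomorphism $\T\to I/I^{m+1}$. It is killed by the order of $u$, and $\T$ is divisible, so it is zero. The claim now follows from $D_{m+1}(E)=1$.

In general, a relation $t-1\in\mathfrak tI+I^{m+1}$ already holds in a finitely generated subgroup $E_0$. The group $T_0=\T\cap E_0$ is finite, so it embeds in a finite quotient $E_1$ of $E_0$. The relation persists in the central product of $E_1$ and $\T$ over $T_0$. This is a torsion group of class at most $c+1$, so $t$ is trivial. The claim is proved.

Since $\T$ is an injective abelian group, our homomorphism has a left inverse $\chi$. The map $\phi(x)=\chi(x-1)$ satisfies $\phi(tx)=t+\phi(x)$. Hence $x\mapsto x\,\phi(x)^{-1}$ induces a set-theoretic section $G\to E$. Its cocycle is
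\[ \phi(xy)-\phi(x)-\phi(y)=\chi\big((x-1)(y-1)\big), \]
which has degree at most $m$ in each variable.
\end{proof}

\end{document}
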